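# Viro's patchworking for Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Viro's patchworking reads the topology of a real hypersurface from a triangulation with a sign at each vertex. We prove an arithmetic patchworking theorem over henselian valued fields, in every dimension and codimension. It recovers the integral $\ell$-adic cohomology of a subvariety of a torus, with its full Galois action, from its initial degenerations whenever these are smooth. For hypersurfaces and complete intersections given by a triangulation we obtain a closed formula, in terms of Kummer classes of the coefficients and the adelic beta function of Anderson and Ihara.

## 1. Introduction

Let $f$ be a general Laurent polynomial with $n$-dimensional Newton polytope $\Delta$, and let $Z$ be its zero locus in $T=\mathbb G_m^n$. In its cohomological form, Kushnirenko's theorem says that $H^*(T,Z)$ is concentrated in degree $n$, where its rank is the normalized volume $\operatorname{Vol}(\Delta)$. Over a field that is not algebraically closed this group also carries a Galois action, which depends on the coefficients. For $n=1$ the action records the splitting field of $f$. For a plane cubic it records the Tate module.

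Over $\mathbb R$, Viro [Vi] showed that near the tropical limit the real locus is determined by a triangulation and the signs of the coefficients. Jaramillo Puentes and Pauli [JP] replaced signs by square classes in an arbitrary field. Their *enriched tropical hypersurfaces* compute the quadratic forms attached to zero-dimensional intersections. This raises the question of what Viro's theorem itself becomes over other fields. We answer it for étale cohomology.

Throughout, $K$ is a henselian field with a nontrivial real valuation, residue field $k$ of characteristic $p\ge0$, and absolute Galois group $\Gamma$. Examples are $\mathbb Q_p$, $k(\!(t)\!)$ and the Puiseux field $k\{\!\{t\}\!\}$. We fix a prime $\ell\ne p$. Cohomology is taken over the algebraic closure.

**Definition 1.1.** A Laurent polynomial $f=\sum a_ux^u$ over $K$ with $\dim\Delta=n$ is *simplicial* if, for each $w\in\mathbb R^n$, the exponents minimizing $\operatorname{val}(a_u)+\langle u,w\rangle$ are affinely independent. These sets of exponents are then the simplices of a triangulation $\tau$ of $\Delta$, with vertex set $V=\{v_0,\dots,v_s\}$. We call $f$ *tame* if the normalized volumes of the simplices are invertible in $k$.

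Polynomials whose coefficients have generic valuations are simplicial.

**Definition 1.2.** Let $R(\tau)$ be the quotient of $\mathbb Z[L_v^{\pm1}:v\in V]$ by the relations
$$\prod_{v\in J}(1-L_v)=0,\qquad \prod_{v\in V}L_v^{\lambda(v)}=1,$$
where $J\subset V$ is not a simplex of $\tau$ and $\lambda:\mathbb Z^n\to\mathbb Z$ is affine.

The letter $m$ runs over the positive integers invertible in $k$, and $\hat{\mathbb Z}'=\varprojlim\mathbb Z/m$. Take compatible primitive roots of unity $\zeta_m$ as in §2.3, and choose compatible roots $a_v^{1/m}$. For $\gamma\in\Gamma$, define $\chi(\gamma),\kappa_v(\gamma)\in\hat{\mathbb Z}'$ by
$$\gamma\zeta_m=\zeta_m^{\chi(\gamma)},\qquad \gamma a_v^{1/m}=\zeta_m^{\kappa_v(\gamma)}a_v^{1/m}.$$
Let $\psi^c$ be the substitution $L_v\mapsto L_v^c$. Finally, let $\beta_\gamma(X,Y)$ be the adelic beta function, recalled in §2.3. It does not depend on $f$, and it interpolates Jacobi sums.

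**Theorem 1.3 (Main Theorem).** *Let $f$ be simplicial and tame. Then $H^i(T,Z;\mathbb Z_\ell)=0$ for $i\neq n$, and there is an isomorphism*
$$H^n(T,Z;\mathbb Z_\ell(n))\cong R(\tau)\otimes\mathbb Z_\ell$$
*under which $\gamma\in\Gamma$ acts by*
$$\gamma(\xi)=\psi^{\chi(\gamma)}(\xi)\cdot\prod_{v\in V}L_v^{-\kappa_v(\gamma)}\cdot\prod_{j=1}^{s}\beta_\gamma(L_{v_0}\cdots L_{v_{j-1}},L_{v_j}).\tag{1}$$

Formula (1) describes the integral representation, including all its extension classes. It follows from a general gluing theorem.

For $Z\subset T$ of dimension $d$, let $Z^{[m]}$ be its preimage under the $m$-th power map. Its *Alexander module* is $A(Z)=\varprojlim H^d(Z^{[m]},\mathbb Z_\ell(d))$, with the limit taken along traces. The group $\pi=\varprojlim T[m]$ acts on it. One calls $Z$ *schön* if its initial degenerations are smooth. These are indexed by the cells $C$ of a polyhedral complex $\Sigma$, and each cell has its own Alexander module $A_C$, defined over $\bar k$ (see §4.1).

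**Theorem 1.4 (Patchworking).** *For a schön subvariety $Z\subset T$ of any codimension, specializations and residues give a $\Gamma$-equivariant exact sequence*
$$0\to A(Z)\to\bigoplus_{w\text{ vertex of }\Sigma}A_w\to\bigoplus_{e\text{ bounded edge of }\Sigma}A_e,$$
*and $H^{d-i}(Z,\mathbb Z_\ell(d))\cong H_i(\pi,A(Z))$ for all $i$.*

In Section 5 we derive the following from the Main Theorem.

- Formula (1) also gives the middle cohomology of projective hypersurfaces and complete intersections, modulo ambient classes.
- Over a local field of characteristic zero it holds with finite coefficients even for $\ell=p$ and without tameness, provided Viro's parameter $t$ is small enough.
- When $k$ is finite, Frobenius acts semisimply.
- For plane curves with unimodular $\tau$, the $2$-torsion of the Jacobian is governed by square classes and the odd vertices of [JP]. For surfaces, square classes no longer suffice (Example 4.2).

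### 1.1. Related work and strategy

Markwig, Payne and Shaw [MPS] use enriched tropical curves to decide the rationality of bitangents to quartics. Tiggemann [Ti] introduces phase structures over arbitrary fields as a step towards positive-dimensional intersections.

The closest arithmetic results concern curves. Dokchitser [Do] computes the tame part of $H^1$ of a plane curve, with $\mathbb Q_\ell$-coefficients, from its Newton subdivision. Ihara and Nakamura [IN] glue the Galois action for maximally degenerate curves from that for $\mathbb P^1\setminus\{0,1,\infty\}$. In higher dimension, tropical methods give limit Hodge numbers and weight-graded pieces [KaS, IKMZ], and bounds on real Betti numbers [RS].

The ring $R(\tau)$ is the $K$-group of the toric stack defined by the cone over $\tau$. Over $\mathbb C$ its appearance is familiar from mirror symmetry, where monodromy corresponds to tensoring with line bundles [BH, Ir, GS]. The last factor of (1) is a Galois counterpart of the Gamma class. The idea that the Gamma class is assembled from local tropical contributions appears in [AGIS].

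The difficulty is that the nearby-cycle spectral sequence determines cohomology only up to extensions. We avoid this by passing to the tower of covers $Z^{[m]}$. In the limit every piece has cohomology in a single degree, by a principle of Gabber and Loeser [GL]. The global module then embeds in the sum of the local ones, so no extension problem remains.

### 1.2. Outline

Section 2 treats Alexander modules and computes them for simplices. Section 3 sets up the degenerations. Theorems 1.4 and 1.3 are proved in Section 4, and the applications are in Section 5.

## 2. Introduction to Alexander modules

### 2.1. Kummer towers

In this section $T$ is an $n$-dimensional torus over an algebraically closed field in which all $m$ are invertible, and $\Lambda=\mathbb Z/\ell^\nu$. We treat two kinds of sheaves together.

- **(a)** $Z\subset T$ is smooth and closed of pure dimension $d$, and $\mathcal F=\Lambda_Z$.
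- **(b)** $Z$ is a smooth hypersurface, possibly empty, $\mathcal F$ is the extension by zero of $\Lambda_{T\setminus Z}$, and $d=n$.

Thus $H^*(T,\mathcal F)$ is $H^*(Z)$ in case (a) and $H^*(T,Z)$ in case (b). In both cases $\mathcal F[d]$ is perverse.

**Definition 2.1.** The *Alexander module* of $\mathcal F$ is the $\mathbb Z_\ell[[\pi]]$-module
$$A(\mathcal F)=\varprojlim_{m,\nu}H^d(T,[m]^*\mathcal F(d)),$$
where the transition maps in $m$ are traces.

All groups at finite level are finite, so inverse limits are exact.

**Lemma 2.2.** *We have $\varprojlim_mH^i(T,[m]^*\mathcal F)=0$ for $i\ne d$, and*
$$\varprojlim_\nu H^{d-i}(T,\mathcal F(d))\cong H_i(\pi,A(\mathcal F)).$$

*Proof.* For the first statement, which is a variant of a result of [GL], it suffices to show that $\varprojlim H^i(T,[m]^*P)=0$ for $i\neq0$ and every perverse $\mathbb F_\ell$-sheaf $P$. For $i>0$ this is Artin vanishing. For $i<0$ we use induction on $n$.

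Let $q:T=\mathbb G_m\times T'\to T'$ be the projection and put $P_m=([m]\times\mathrm{id})^*P$. The complex $Rq_*P_m$ has at most two perverse cohomology sheaves, $N_m$ in degree $-1$ and $M_m$ in degree $0$. Moreover $q^*N_m[1]$ is the largest subobject of $P_m$ pulled back from $T'$ [BBD, 4.2.6]. Hence pullback embeds $N_m$ in $N_{m'}$ for $m\mid m'$.

Nearby cycles along $\{1\}\times T'$, suitably shifted, are exact, and they take the same value on $P_m$ as on $P$. So all $N_m$ embed in one perverse sheaf of finite length, and they stabilize. From then on the trace is multiplication by the degree. The system $(N_m)$ is therefore pro-zero.

Now allow one level $m$ on $\mathbb G_m$ and another level $m''$ on $T'$, which does not change the limit. The group in question lies in an exact sequence between $H^{i+1}(T',[m'']^*N_m)$ and $H^i(T',[m'']^*M_m)$. The former dies in the limit over $m$. The latter dies in the limit over $m''$, by induction.

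For the second statement, $[m]$ is a $T[m]$-torsor. It gives a spectral sequence
$$H_i\big(T[m],H^j(T,[m]^*\mathcal F)\big)\Rightarrow H^{j-i}(T,\mathcal F)$$
compatible with traces. In the limit only the row $j=d$ survives. $\square$

### 2.2. Residues

Let $\iota:T=\mathbb G_m\times T'\to\mathbb A^1\times T'$ be the inclusion. Suppose the closure of $Z$ is smooth over $\mathbb A^1$ along $\{0\}\times T'$. Its fibre at $0$ defines a sheaf $\mathcal F_0$ of the same kind, with $d-1$ in place of $d$. The Kummer class of the first coordinate identifies $R^1\iota_*\mathcal F$ with $\mathcal F_0(-1)$, and the higher direct images vanish. We get a *residue*
$$\operatorname{Res}:H^d(T,\mathcal F(d))\to H^{d-1}(T',\mathcal F_0(d-1)).$$

Residues commute with traces along isogenies of invertible degree that respect the partial compactifications. Indeed, such a map is locally $y\mapsto y^e$ in the normal direction, and the norm of $y$ is $\pm y^e$. In particular we obtain $\operatorname{Res}:A(\mathcal F)\to A(\mathcal F_0)$.

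### 2.3. Fermat towers and the adelic beta function

Let $\Phi_m$ be the affine curve $x^m+y^m=1$, and put $\partial=\{xy=0\}$. The group $H_1(\Phi_m,\partial;\mathbb Z_\ell)$ is free of rank one over $\mathbb Z_\ell[\mu_m^2]$. It is generated by the path $\delta:t\mapsto(t^{1/m},(1-t)^{1/m})$, $0\le t\le1$ [An1]. Let $X$ and $Y$ multiply the two coordinates by $e^{2\pi i/m}$. The *adelic beta function* is defined by
$$\gamma\delta=\beta_\gamma(X,Y)\,\delta,\qquad\gamma\in\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q),$$
for all $m$ at once. See [Ih, An2] for its description by Jacobi sums and cyclotomic units, which we do not need.

Let $J=\{0,\dots,r\}$. Let $T_J$ be the torus of $\mathbb P^r$, and let $A_J$ be the Alexander module of kind (b) of the hyperplane $\sum z_j=0$. It is a module over
$$R_J=\varprojlim\mathbb Z_\ell[\mu_m^J/\mu_m].$$
Write $L_j\in R_J$ for multiplication of $z_j$ by $e^{2\pi i/m}$, so that $\prod L_j=1$. We first work over $\bar{\mathbb Q}\subset\mathbb C$.

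**Proposition 2.3.** *The $R_J$-module $A_J$ is free on a generator $\delta_J$, which depends only on an orientation of $\mathbb R^J/\mathbb R(1,\dots,1)$. The residue along $z_j=0$ is linear over the map $L_j\mapsto1$. Up to a sign depending only on $r$, it sends $\delta_J$ to $\delta_{J\setminus j}$ with the boundary orientation. Moreover*
$$\gamma\delta_J=B^J_\gamma\delta_J,\qquad B_\gamma^J=\prod_{j=1}^r\beta_\gamma(L_0\cdots L_{j-1},L_j).$$

*Proof.* Let $U_J=\mathbb P^r\setminus\{\sum z_j^m=0\}$, and let $\partial$ be the union of the coordinate hyperplanes. Together with the Fermat hypersurface these have normal crossings. Poincaré duality therefore identifies the level $m$ term of $A_J$ with $H_r(U_J,\partial;\mathbb Z_\ell)$. It turns traces into push-forwards and residues into boundary maps.

The variety $U_J$ is the quotient of $\{\sum z_j^m=1\}$ by the free action of $\mu_m$. Following Pham [Ph], shrink the imaginary parts of the numbers $z_j^m$ to zero. Then shrink the negative ones to zero, rescaling to keep the sum equal to $1$. A coordinate that reaches zero stays there, so this lifts to an equivariant deformation retraction preserving $\partial$. Its image is the union of the translates of the simplex $\delta_J=\{z_j\ge0\text{ for all }j\}$, and $\partial$ meets the image in its $(r-1)$-skeleton. This proves freeness and the statements on residues.

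Let $J'$ be obtained from $J$ by merging $0$ and $1$. The morphism of pairs
$$(\Phi_m,\partial)\times(U_{J'},\partial)\to(U_J,\partial),\qquad \big((x,y),(z:z_2:\dots:z_r)\big)\mapsto(xz:yz:z_2:\dots:z_r)$$
is defined over $\mathbb Q$ and sends $\delta\times\delta_{J'}$ to $\pm\delta_J$. Hence $B^J_\gamma=\beta_\gamma(L_0,L_1)\,B_\gamma^{J'}(L_0L_1,L_2,\dots,L_r)$, and the formula follows by induction. $\square$

Residues are Galois equivariant, so
$$B^J_\gamma|_{L_j=1}=B_\gamma^{J\setminus j}.\tag{2}$$

Fix a homomorphism from the algebraic integers to $\bar k$. Let $\zeta_m$ denote the image of $e^{2\pi i/m}$, and also its lift to a root of unity of the same order in $\bar K$. The pairs above have normal crossings compactifications over $\mathbb Z[1/m\ell]$. So their homology groups form lisse sheaves there, and Proposition 2.3 specializes to $\bar k$.

Through its action on $\bar k$, an element $\gamma\in\Gamma$ determines an element of $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$, up to inertia at $p$. That inertia acts trivially on these groups. This defines $\beta_\gamma$ in (1).

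## 3. Introduction to tropical degenerations

### 3.1. Initial degenerations

Let $\mathcal O$ be the valuation ring of $\bar K$. Fix also a complete algebraically closed extension $\Omega$ of $\bar K$ with value group $\mathbb R$. The following constructions make sense over either field.

Let $P\subset\mathbb R^n$ be a point or a box whose corners have coordinates in the value group. Set
$$\mathcal T_P=\operatorname{Spec}\mathcal O\big[\,ax^u:\operatorname{val}(a)+\langle u,w\rangle\ge0\text{ for all }w\in P\,\big].$$
Its generic fibre is $T$. For a closed subscheme $Z\subset T$ over $K$ of pure dimension, let $\mathcal Z_P$ be its closure in $\mathcal T_P$. For a point $w$, the special fibres $Z_w\subset T_w$ form the *initial degeneration* at $w$.

We call $Z$ *schön* if all $Z_w$ are smooth. Every $\bar K$-point of $Z$ extends to some $\mathcal Z_w$. So in this case $Z$ is smooth, and each $\mathcal Z_w$ is smooth over $\mathcal O$. We assume this from now on.

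### 3.2. Adapted complexes

**Definition 3.1.** Let $\Sigma$ be a finite polyhedral complex covering $\mathbb R^n$ in which every cell has a vertex. Assume its cells are cut out by inequalities with integer slopes and constants in $\operatorname{val}(\bar K^\times)$. We call $\Sigma$ *adapted* to $Z$ if there is a finite set $\mathcal G$ of equations of $Z$ such that:

- their initial forms generate the ideal of $Z_w$ for every $w$;
- the set of minimal terms of each $g\in\mathcal G$ is constant on each open cell.

For a hypersurface, take $\mathcal G=\{f\}$ and the complex dual to its Newton subdivision, refined if $\dim\Delta<n$. In general, the homogenized ideal has finitely many initial ideals [MS, §2.5], so they are generated in bounded degree. Take for $\mathcal G$ the dehomogenized elements of minimal support in those degrees, and for $\Sigma$ a common refinement of their complexes.

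For a cell $C$, consider the monomials $ax^u$ with $\operatorname{val}(a)+\langle u,w\rangle=0$ on all of $C$. Their reductions span the coordinate ring of a torsor $T_C$ under a torus of dimension $n-\dim C$. Divide each $g\in\mathcal G$ by a term that is minimal on $C$. The resulting initial forms define a subscheme $Z_C\subset T_C$.

For $w$ in the interior of $C$ we have
$$(T_w,Z_w)\cong\mathbb G_m^{\dim C}\times(T_C,Z_C),$$
so $Z_C$ is smooth. The pair $(T_C,Z_C)$ is canonical, and $\Gamma$ acts on it semilinearly.

### 3.3. Local models

Work over $\Omega$. Choose coordinates so that $C$ is parallel to the first $c=\dim C$ axes. Let $P\subset C$ be a $c$-dimensional box of one of two types:

1. $P$ lies in the interior of $C$;
2. $C$ is an edge, and $P$ joins an endpoint $w$ of $C$ to an interior point $w'$.

Then $\mathcal T_P$ is the product of
$$\mathcal D=\prod_{i=1}^c\operatorname{Spec}\mathcal O_\Omega[x_i,y_i]/(x_iy_i-b_i),\qquad 0<\operatorname{val}(b_i)<\infty,$$
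and a torus with special fibre $T_C$. The components of the special fibre of $\mathcal D$ correspond to the corners of $P$. Let $D_0$ be the whole special fibre in type 1, and the component of $w'$ in type 2.

**Lemma 3.2.** *The closure $\mathcal Z_P$ meets $D_0\times T_C$ in $D_0\times Z_C$, and it is smooth over $\mathcal D$ along this locus.*

*Proof.* The normalized equations $g$ are regular on $\mathcal T_P$. Their non-minimal terms vanish on $D_0\times T_C$, so the intersection lies in $D_0\times Z_C$. It contains the initial degenerations at the corners that belong to $D_0$, and these are dense in $D_0\times Z_C$. So the two agree as sets.

At a point of this set, choose $\operatorname{codim}Z$ of the equations whose initial forms cut out $Z_C$ transversally. Near the point they define a scheme $W\supset\mathcal Z_P$ that is smooth over $\mathcal D$. Since $\mathcal D$ is normal, we may shrink $W$ to be integral. Its generic fibre has dimension $\dim Z$ and contains a nonempty open part of $Z$ as a closed subscheme. Hence $W=\mathcal Z_P$ near the point. $\square$

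In type 2, write $e=C$. The component of $w$ is a partial compactification $T_w\cup T_e\cong\mathbb A^1\times T_e$. By the lemma, $Z_w$ satisfies the hypothesis of §2.2, with fibre $Z_e$.

## 4. Patchworking Galois representations

### 4.1. Notation and conventions

Let $Z$ be schön, $\Sigma$ adapted, and $\mathcal F$ of kind (a) or (b). Write $\mathcal F_w$ and $\mathcal F_C$ for the sheaves of the same kind defined by $Z_w$ and $Z_C$.

The map $[m]:\mathcal T_{w/m}\to\mathcal T_w$ is finite étale. So $Z^{[m]}$ is schön and $\frac1m\Sigma$ is adapted to it. Let $A_C$ be the Alexander module of $\mathcal F_C$, formed with the tower $T_{C/m}\to T_C$. It carries an action of $\Gamma$. For an endpoint $w$ of an edge $e$, we have an equivariant residue $\operatorname{Res}_{w,e}:A_w\to A_e$.

Write $\Psi$ for nearby cycles. The pair $(\mathcal T_w,\mathcal Z_w)$ is smooth, so $\Psi\mathcal F=\mathcal F_w$ on this model. This gives equivariant specialization maps $\operatorname{sp}_w:A(\mathcal F)\to A_w$.

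We use three results of Berkovich, for constructible $\Lambda$-sheaves on varieties over $\Omega$.

- Algebraic and analytic étale cohomology agree [Be1, §7.5].
- The cohomology of an affinoid domain is the direct limit of the cohomology of its open neighbourhoods [Be1, §4.3].
- For an affine model over $\mathcal O_\Omega$, the cohomology of the associated affinoid is that of $\Psi\mathcal F$ on the special fibre, functorially in the model [Be2, §§4–5].

### 4.2. The patchworking theorem

Together with Lemma 2.2, the following proves Theorem 1.4.

**Theorem 4.1.** *For $\mathcal F$ of either kind, the sequence*
$$0\to A(\mathcal F)\xrightarrow{\operatorname{sp}}\bigoplus_{w}A_w\to\bigoplus_{e\text{ bounded}}A_e$$
*is exact. The second map adds the residues from the two endpoints of each edge.*

*Proof.* Extending scalars to $\Omega$ changes neither the groups nor the maps. Let $\operatorname{trop}:T^{\mathrm{an}}\to\mathbb R^n$ be the coordinatewise valuation, which is a proper map. Consider the sheaves
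$$\mathcal H^i_m=R^i\operatorname{trop}_*\big([m]_*[m]^*\mathcal F\big)^{\mathrm{an}}$$
on $\mathbb R^n$. We omit Tate twists. Steps 1 and 2 are written for $m=1$. For general $m$, apply them to $Z^{[m]}$.

By the results just recalled, for a point or box $P$,
$$R\Gamma(P,R\operatorname{trop}_*\mathcal F^{\mathrm{an}})=R\Gamma\big((\mathcal T_P)_s,\Psi\mathcal F\big),\tag{3}$$
where the subscript denotes the special fibre. In particular, the stalk of $\mathcal H_1^i$ at $w$ is $H^i(T_w,\mathcal F_w)$. For the boxes of §3.3, Lemma 3.2 and smooth base change give
$$\Psi\mathcal F|_{D_0\times T_C}=(\Psi_{\mathcal D}\Lambda)|_{D_0}\boxtimes\mathcal F_C.\tag{4}$$

*Step 1: the sheaves are constant on open cells.* Let $P$ be of type 1. By (4) and the Künneth formula, (3) is the tensor product of $R\Gamma(T_C,\mathcal F_C)$ with the cohomology of a product of closed annuli. The latter is the exterior algebra on the Kummer classes of $x_1,\dots,x_c$. It does not change when the annuli shrink to circles. So restriction from $P$ to each of its points is an isomorphism.

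*Step 2: generization along an edge is the residue.* Let $P=[w,w']\subset e$ be of type 2, with $\operatorname{val}(x_1)$ increasing away from $w$. We have $T_{w'}=\mathbb G_m\times T_e$, and $H^d(T_e,\mathcal F_e)=0$ by Artin vanishing. Taking the coefficient of the Kummer class of $x_1$ is therefore an isomorphism
$$\rho:H^d(T_{w'},\mathcal F_{w'})\to H^{d-1}(T_e,\mathcal F_e).$$

By Step 1, a class $\xi$ in the stalk at $w$ extends uniquely to a class in (3). Its generization is the restriction $\xi'$ of this extension to $w'$.

By (4), the top cohomology sheaf of $\Psi\mathcal F$ is $R^1\Psi\mathcal F\cong\mathcal F_e$. It is supported on the double locus $T_e$ and generated by the Kummer class of $x_1$. The residues along $T_e$ from both components factor through
$$H^d\big((\mathcal T_P)_s,\Psi\mathcal F\big)\to H^{d-1}(T_e,R^1\Psi\mathcal F).$$
Comparing the coefficients of this Kummer class gives $\operatorname{Res}_{w,e}(\xi)=\rho(\xi')$.

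At the other endpoint of a bounded edge, $x_1$ is replaced by $x_1^{-1}$, and so $\rho$ by $-\rho$. Thus classes at the two endpoints have the same generization exactly when their residues sum to zero.

*Step 3: passage to the limit.* For a sheaf that is constant on open cells, the open star of a cell is acyclic, and its group of sections is the stalk on that cell (see [KS, §8.1]). Hence $H^*(\mathbb R^n,\mathcal H_m^i)$ is computed by a finite complex of sums of stalks, functorially in $m$.

By Lemma 2.2, the stalks have inverse limit zero for $i\ne d$. So the limit of the Leray spectral sequences has a single row, and
$$A(\mathcal F)=\varprojlim_{m,\nu}H^0(\mathbb R^n,\mathcal H^d_m).$$
Every cell has a vertex, and its vertices are connected by its bounded edges. A global section is therefore a family of germs at the vertices whose generizations agree on the bounded edges. Step 2 finishes the proof. $\square$

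In particular, schön varieties with the same initial degenerations have isomorphic Galois representations. Over $k\{\!\{t\}\!\}$, the higher-order terms of the coefficients of a schön hypersurface do not matter.

### 4.3. A combinatorial formula for the Galois action

We first test formula (1) on an example. Let $I\subset R(\tau)$ be the ideal generated by all $1-L_v$. We will see that it corresponds to $H^{n-1}(Z)/H^{n-1}(T)$.

**Example 4.2.** Let
$$f=a_0+a_1x_1+\dots+a_nx_n+\frac{a_{n+1}}{x_1\cdots x_n},\qquad z=\frac{a_1\cdots a_{n+1}}{a_0^{n+1}},$$
with $\operatorname{val}z>0$. Then $R(\tau)=\mathbb Z[L]/(1-L)^{n+1}$. The Kummer factor in (1) is $L^{-\kappa}$, where $\kappa$ is the Kummer cocycle of $z$. Put $y=1-L$.

For $n=2$ the beta factor is $1$ modulo $I^2$ (see the proof of Corollary 5.5). So on $I$ we get
$$\gamma y=\chi\cdot\Big(y+\big(\kappa-\tfrac{\chi-1}2\big)y^2\Big),\qquad\gamma y^2=\chi^2y^2.$$
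This is a twist of the Kummer extension of $-z$. For $\ell\neq3$ the module $I\otimes\mathbb Z_\ell$ is $H^1$ of the compactified curve. The formula agrees with its Tate parameter, whose leading term is $(-z)^3$.

For $n=3$, take $K=\mathbb C(u)\{\!\{t\}\!\}$, with $a_1=t$ or $a_1=u^2t$ and all other $a_i=1$. Both choices give the same enriched tropical surface in the sense of [JP]. In the first case $\Gamma$ acts trivially on $H^2(Z,\mathbb F_2)$. In the second, some element acts on its quotient $I/2I$ as $L^{2}=1+y^2\ne1$. So square classes do not determine even the mod $2$ cohomology of a surface.

The proof needs one combinatorial statement. Let $S\subset\prod_\sigma R_\sigma$ be the ring of families, indexed by the $n$-simplices of $\tau$, that agree in $R_J$ on each common facet $J$. The group $\pi=\operatorname{Hom}(\mathbb Z^n,\varprojlim\mu_m)$ maps to each $R_\sigma$, and to $R_V$, by evaluation at the vertices.

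**Proposition 4.3.** *If $f$ is tame, then $S$ is free of rank $\operatorname{Vol}(\Delta)$ over $\mathbb Z_\ell[[\pi]]$, the map $R_V\to S$ is surjective, and the ring of coinvariants is $S_\pi=R(\tau)\otimes\mathbb Z_\ell$.*

*Proof.* A regular triangulation has a shelling $\sigma_1,\dots,\sigma_N$ [DRS, §9.5]. Let $J_i$ be the set of $v\in\sigma_i$ for which $\sigma_i\setminus v$ lies in an earlier simplex. The faces of $\sigma_i$ lying in no earlier simplex are exactly those containing $J_i$. We have $J_i\ne\sigma_i$ because $\Delta$ is a ball. Put $g_i=\prod_{v\in J_i}(1-L_v)$.

Let $S_i\subset S$ consist of the families vanishing on $\sigma_1,\dots,\sigma_{i-1}$. The $\sigma_i$-component of such a family is divisible by $1-L_v$ for each $v\in J_i$. These $L_v$ are part of a basis of $\varprojlim\mu_m^{\sigma_i}/\mu_m$, so the elements $1-L_v$ form a regular sequence. The component is therefore divisible by $g_i$.

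Conversely, $g_iR_V$ maps into $S_i$. Hence $R_V\to S$ is surjective and $S_i/S_{i+1}\cong R_{\sigma_i}$. By tameness, $R_{\sigma_i}$ is free of rank $\operatorname{Vol}(\sigma_i)$ over $\mathbb Z_\ell[[\pi]]$. This proves the first two claims and gives a surjection $R(\tau)\otimes\mathbb Z_\ell\to S_\pi$.

It remains to generate the group $R(\tau)$ by $\operatorname{Vol}(\Delta)$ elements. Let $I_i=(g_i,\dots,g_N)\subset R(\tau)$, so that $I_1=R(\tau)$. If $v\notin\sigma_i$, then $J_i\cup\{v\}$ is either a non-face or contains some $J_j$ with $j>i$. Thus $L_v$ acts trivially on $I_i/I_{i+1}$. This quotient is therefore a cyclic module over the group ring of $\mathbb Z^{\sigma_i}/\{\text{affine functions}\}$, a group of order $\operatorname{Vol}(\sigma_i)$. $\square$

The proposition also shows that the profinite powers of the $L_v$ in (1) make sense.

*Proof of Theorem 1.3.* Let $\Sigma$ be dual to $\tau$, and let $C$ be the cell dual to a simplex $J$. The map $x\mapsto(a_v^{1/m}x^v)_{v\in J}$ reduces to
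$$\phi_m:T_{C/m}\to T_J.$$
Up to translation this is an isogeny of degree $\operatorname{Vol}(J)$, which is invertible in $k$. It pulls the Fermat hypersurface of degree $m$ back to $Z^{[m]}_{C/m}$. In particular, $Z$ is schön.

The kernel of the isogeny is killed by $\operatorname{Vol}(J)$, so the two towers are cofinal in one another. Traces thus give isomorphisms $\phi_*:A_C\to A_J$ that commute with residues.

An orientation of $\mathbb R^n$ orients $\mathbb R^\sigma/\mathbb R(1,\dots,1)$ for each $n$-simplex $\sigma$, and so fixes the generators $\delta_\sigma$. Adjacent simplices induce opposite orientations on their common facet. By Proposition 2.3 and Theorem 4.1 in case (b), the assignment $(\xi_\sigma)\mapsto(\phi_*^{-1}(\xi_\sigma\delta_\sigma))$ identifies $S$ with $A(\mathcal F)$.

Lemma 2.2 and Proposition 4.3 now give the vanishing for $i\neq n$ and the isomorphism in degree $n$. The map to $H^n(T,\mathbb Z_\ell(n))$ sends $\delta_\sigma$ to a generator and is invariant under translations. So its kernel is $I\otimes\mathbb Z_\ell$.

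By the definition of $\kappa_v$,
$$\gamma\circ\phi_m=\Big(\prod_{v\in\sigma}L_v^{\kappa_v(\gamma)}\Big)\circ\phi_m\circ\gamma.$$
Also $\gamma L_v=L_v^{\chi(\gamma)}\gamma$ and $\gamma\delta_\sigma=B^\sigma_\gamma\delta_\sigma$. Hence $\gamma$ acts on the $\sigma$-component of $S$ by
$$\xi_\sigma\mapsto\psi^{\chi(\gamma)}(\xi_\sigma)\cdot\prod_{v\in\sigma}L_v^{-\kappa_v(\gamma)}\cdot B^\sigma_\gamma.$$
By (2), the multiplier is the image of the single element $\prod_{v\in V}L_v^{-\kappa_v(\gamma)}\cdot B^V_\gamma$ of $R_V$. An element of $S$ is determined by its components. So (1) holds on $S$, and therefore on $S_\pi$. $\square$

## 5. Arithmetic Bézout, Viro and Harnack theorems

### 5.1. Projective hypersurfaces and complete intersections

For a facet $G$ of $\Delta$, setting $L_v=1$ for $v\notin G$ defines a restriction map $R(\tau)\to R(\tau|_G)$. Let $R^\circ(\tau)$ be the intersection of the kernels over all facets.

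**Corollary 5.1.** *Let $f$ be simplicial and tame. Let $X$ be a smooth torus-invariant open subset of the toric variety of $\Delta$, and $\bar Z$ the closure of $Z$ in $X$. For $\Lambda=\mathbb Z_\ell$ or $\mathbb Z/\ell^\nu$,*
$$H^n(X,\bar Z;\Lambda(n))=\ker\Big(R(\tau)\otimes\Lambda\to\bigoplus_GR(\tau|_G)\otimes\Lambda\Big),$$
*with the action (1). Here $G$ runs over the facets whose orbits lie in $X$.*

*Proof.* The truncation of $f$ to any face is again simplicial and tame. Hence $\bar Z$ meets every orbit transversally. By purity and Theorem 1.3, the cohomology of the pair with supports in an orbit of codimension $c$ lies only in degree $n+c$. So orbits with $c\geq2$ do not affect $H^n$, and $H^n(X,\bar Z)$ is the common kernel of the residues along the boundary divisors.

Suppose $\sigma$ has a facet in $G$, and let $w$ be the vertex dual to $\sigma$. Add the divisor of $G$ to $\mathcal T_w$. The result is smooth over $\mathcal O$, and the closure of $Z$ is smooth and transversal to that divisor. So the residue commutes with $\operatorname{sp}_w$, at each level $m$. By Proposition 2.3 and the injectivity in Theorem 4.1, it is the restriction map up to sign. $\square$

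**Corollary 5.2.** *Let $Y\subset\mathbb P^n$ be cut out by $c\le n$ forms of positive degrees $d_i$. Assume their dehomogenizations $f_i$ have the full simplices of size $d_i$ as Newton polytopes. Assume also that $f_1+y_2f_2+\dots+y_cf_c$ is simplicial and tame, with triangulation $\tau$. Then*
$$\big(H^{n-c}(Y,\mathbb Z_\ell)/H^{n-c}(\mathbb P^n,\mathbb Z_\ell)\big)(n)\cong R^\circ(\tau)\otimes\mathbb Z_\ell,$$
*with the action (1).*

*Proof.* The toric variety $X$ of this polynomial is the projective bundle of $\bigoplus\mathcal O(d_i)$, of dimension $n+c-1$. The complement $X\setminus\bar Z$ is an $\mathbb A^{c-1}$-bundle over $\mathbb P^n\setminus Y$. Comparing compactly supported cohomology gives
$$H^{n+c-1}(X,\bar Z)(n+c-1)=H^{n-c+1}(\mathbb P^n,Y)(n).$$
The map $H^{n-c+1}(\mathbb P^n,\mathbb Z_\ell)\to H^{n-c+1}(Y,\mathbb Z_\ell)$ is injective, so the right side is the stated quotient. Now apply Corollary 5.1. $\square$

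For $c=n$ this is a Galois-equivariant Bézout theorem. It computes the reduced permutation module of the $d_1\cdots d_n$ intersection points.

### 5.2. Local fields

The next statement has the form of Viro's original theorem. It allows any residue characteristic and any triangulation.

**Corollary 5.3.** *Let $E$ be $\mathbb R$ or a $p$-adic field, and let $N\geq1$. Let*
$$f_t=\sum_{v\in V}\alpha_vt^{\varphi(v)}x^v,\qquad\alpha_v\in E^\times,\quad\varphi(v)\in\mathbb Z,$$
*be simplicial over $E(\!(t)\!)$. Then for all $t\in E^\times$ of sufficiently small absolute value,*
$$H^n(T,Z(f_t);\mathbb Z/N(n))\cong R(\tau)/N,$$
*and $\operatorname{Gal}(\bar E/E)$ acts by (1), formed with roots of all orders. Corollary 5.1 holds likewise with $\Lambda=\mathbb Z/N$.*

*Proof.* The field $E(\!(t)\!)$ has residue characteristic zero, so Theorem 1.3 and Corollary 5.1 apply to it for every $\ell$. The action (1) depends only on the action of $\gamma$ on $\bar E$ and on the roots of $t$. It therefore defines a finite étale group scheme over $\mathbb G_{m,E}$. Its fibre at $t\in E^\times$ is given by (1) with $a_v=\alpha_vt^{\varphi(v)}$.

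By generic base change [De], the cohomology groups also form a finite étale group scheme over a dense open set $U\subset\mathbb G_m$. The scheme of isomorphisms between the two is finite étale over $U$ and has an $E(\!(t)\!)$-point. Its normalization over $\mathbb A^1$ thus has an $E$-point over $0$ at which it is étale. By the implicit function theorem, it has an $E$-point over every small $t$. $\square$

Complex conjugation fixes the path $\delta$, so its beta factor is $1$. For $E=\mathbb R$ the action is therefore
$$\xi\mapsto\psi^{-1}(\xi)\prod_{a_v<0}L_v.$$

Semisimplicity of Frobenius is conjectural in general. Formula (1) proves it for our varieties.

**Corollary 5.4.** *Let $k=\mathbb F_q$ and let $f$ be simplicial and tame. Every lift $\gamma\in\Gamma$ of Frobenius acts semisimply on $H^n(T,Z;\mathbb Q_\ell)$, and hence on the rational versions of the groups in Corollaries 5.1 and 5.2.*

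*Proof.* Some power $\gamma^h$ preserves every local factor of the finite-dimensional algebra $R(\tau)\otimes\bar{\mathbb Q}_\ell$. In such a factor, $L_v=\omega_v\exp(\eta_v)$. Here the $\omega_v$ are roots of unity, and the $\eta_v$ generate the maximal ideal $\mathfrak m$. The substitution $\psi^{q^h}$ multiplies each $\eta_v$ by $q^h$.

By (1), $\gamma^h$ acts on $\mathfrak m^i/\mathfrak m^{i+1}$ as the scalar $\epsilon q^{hi}$, with $\epsilon\ne0$ independent of $i$. These scalars are distinct. So $\gamma^h$ is semisimple, and hence so is $\gamma$. $\square$

### 5.3. Plane curves and odd vertices

As in [JP], call a lattice point *odd* if all its coordinates are odd. Put $a'_v=-a_v$ for odd $v$, and $a'_v=a_v$ otherwise.

**Corollary 5.5.** *Let $p\neq2$, and let $f$ be simplicial with $\tau$ a unimodular triangulation of the triangle of size $d$. Let $\kappa'_v:\Gamma\to\mathbb F_2$ be the quadratic character of $a'_v$. Then the $2$-torsion of the Jacobian of $\bar Z\subset\mathbb P^2$ is $R^\circ(\tau)/2$, and $\gamma$ acts as multiplication by*
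$$1+\sum_{v\in V}\kappa'_v(\gamma)(1-L_v).$$

*Proof.* The group is given by Corollary 5.2. It lies in $I/2I$, because $R^\circ(\tau)$ is saturated in $I$.

By unimodularity and the proof of Proposition 4.3, $R(\tau)$ is torsion free and $I$ is nilpotent. Taking logarithms of the $L_v$ identifies $R(\tau)\otimes\mathbb Q$ with the Stanley–Reisner ring modulo linear parameters. That ring has a basis in degrees $|J_i|\le2$, so $I^3=0$.

The element $B_\gamma^V$ is symmetric in the $L_v$, since permutations preserve $\delta_V$ up to sign. Its constant term is $1$ by (2). Its linear term is a symmetric element of $\mathbb Z_\ell^V/\mathbb Z_\ell(1,\dots,1)$, hence zero because $|V|\geq3$. So the beta factor acts trivially on $I$.

Put $y_v=1-L_v$. Modulo $2$ we have $\psi^\chi(y_v)=y_v+\varepsilon y_v^2$, where $\varepsilon=(\chi-1)/2$ is the quadratic character of $-1$. The indicator functions of any two parity classes in $\mathbb Z^2$ differ modulo $2$ by an affine function. No neighbour of $v$ has the parity of $v$. Therefore, modulo $2$,
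$$y_v\sum_{u\text{ odd}}y_u=y_v\sum_{u\equiv v}y_u=y_v^2.$$
Thus $\psi^\chi$ acts on $I/2I$ as multiplication by $1+\varepsilon\sum_{u\text{ odd}}y_u$. Combining this with the Kummer factor gives the claim. $\square$

In particular, all $2$-torsion is rational when every $a'_v$ is a square. Over $\mathbb R\{\!\{t\}\!\}$ this is Harnack's sign distribution, which produces curves with the maximal number of real components. The same distribution thus gives plane curves of every degree with rational $2$-torsion over every field $K$ with $p\neq2$.
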